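\documentclass[11pt,a4paper]{amsart}

\usepackage{fullpage}
\usepackage{amsmath,amssymb}
\usepackage[utf8]{inputenc}
\usepackage{enumitem}
\usepackage{hyperref}

\setlist[itemize,1]{label={--\,},leftmargin=*}
\setlist[enumerate,1]{label=(\roman*),leftmargin=*}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{defin*}{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bB}{\mathbf B}
\newcommand{\bD}{\mathbf D}
\newcommand{\one}{\mathbf 1}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fn}{\mathfrak n}
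\newcommand{\fm}{\mathfrak m}
\newcommand{\tri}{\mathrm{tri}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\pdR}{\mathrm{pdR}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Exp}{\mathrm{Exp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Nm}{\mathrm{Nm}}

\title{Classifying trianguline Galois representations \\ by their periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $p$-adic field $K$ we construct a ring of periods whose admissible representations are exactly the trianguline representations of $G_K$, and we determine its structure. This solves a problem raised by Poyeton. We prove that the associated functor is a tensor equivalence between trianguline representations and an explicit category of weakly admissible filtered modules, with no restriction on the dimension, the weights or the parameter. This is the trianguline counterpart of the theorem of Colmez and Fontaine. The modules are graded by characters of $K^\times$ and carry nilpotent operators bound by a single quadratic relation. The proof computes the Tannakian fundamental group of triangulable $\bB_e$-representations together with its local monodromy. As an application we obtain an algebraic local model for the deformations of any trianguline representation.
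\end{abstract}

\maketitle

\setcounter{tocdepth}{1}

\section*{Introduction}

Let $K$ be a finite extension of $\Q_p$, with absolute Galois group $G_K$. Fontaine's method for studying a class of $p$-adic representations of $G_K$ has two steps. The first is to find a ring of periods $\bB$ that trivializes the representations in the class and no others. The second is to show that the extra structure on $\bB$ makes $V\mapsto(\bB\otimes V)^{G_K}$ an equivalence with a category defined by linear algebra. The model for the second step is the following result.

\begin{mainthm}[{\cite{Fon94}, \cite[Th\'eor\`eme A]{CF00}}]\label{intCF}
The functor $V\mapsto(\bB_\st\otimes_{\Q_p}V)^{G_K}$ is a tensor equivalence from semistable representations of $G_K$ to weakly admissible filtered $(\varphi,N)$-modules.
\end{mainthm}

Most of the Galois representations carried by eigenvarieties are not semistable at $p$, nor even Hodge--Tate. They are \emph{trianguline} \cite{Kis03,Col08,KPX14}: their $(\varphi,\Gamma)$-module over the Robba ring, or equivalently their $B$-pair, is a successive extension of objects of rank 1. Trianguline representations of dimension 2 were classified by Colmez \cite{Col08} for $K=\Q_p$ and by Nakamura \cite{Nak09} for general $K$. In higher dimension there are parameter spaces for objects equipped with a triangulation of \emph{regular} parameter; see Chenevier \cite{Che13} and, for reductive groups, Conti, Moakher and Quast \cite{CMQ26}. These spaces omit the parameters for which extensions are obstructed, and they do not describe morphisms or tensor products.

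Poyeton \cite{Poy22} raised the problem of finding a ring that plays for trianguline representations the role that $\bB_\cris$ plays for crystalline ones, with the aim of parametrizing them. He showed that such a ring has to depend on $K$. He also constructed a ring such that the analytic representations admissible for it are trianguline. The converse fails for his ring, and he left open how many periods are missing. The difficulty is not the bare existence of a ring: by a general construction of Fontaine \cite[\S 2]{Fon94}, every Tannakian category of Galois representations is cut out by its ring of matrix coefficients. But that ring only gives back the vector space $V$, and says nothing about the category.

In this paper we carry out both steps of Fontaine's method for all trianguline representations. We take coefficients in $E=\overline\Q_p$, write $\Sigma$ for the set of embeddings $K\to E$, and set $d=[K:\Q_p]$. The weights $h_\tau(\eta)\in E$ of a continuous character $\eta\colon K^\times\to E^\times$ are defined by $\eta(x)=\exp(-\sum_{\tau\in\Sigma}h_\tau(\eta)\tau(\log x))$ for $x$ near 1. Let
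\[ X=\Hom_{\mathrm{cont}}(K^\times,E^\times)\big/\big\{x\mapsto\textstyle\prod_\tau\tau(x)^{k_\tau}\ :\ k_\tau\in\Z\big\}, \]
and let $\chi\in X$ be the class of the cyclotomic character. The weights induce homomorphisms $h_\tau\colon X\to E/\Z$, and the formula $t_N(\eta)=v_p(\eta(p))+\sum_\tau h_\tau(\eta)$ induces a homomorphism $t_N\colon X\to E$. For $\delta\in X$ put
\[ \Sigma(\delta)=\{\tau\in\Sigma : h_\tau(\delta)=0\text{ in }E/\Z\},\qquad
m(\delta)=\begin{cases}1&\text{if }\delta\in\{1,\chi\},\\ d-|\Sigma(\delta)|&\text{otherwise.}\end{cases} \]
We have $m(\delta)=m(\chi\delta^{-1})$, and this number is even if $\delta^2=\chi$ (evaluate at $-1$, or see Lemma \ref{quadratic}). We can therefore fix a family $(\delta_j)_{j\in J}$ in $X$ such that every $\delta$ occurs exactly $m(\delta)$ times in the list $(\delta_j,\chi\delta_j^{-1})_{j\in J}$.

\begin{defin*}
A \emph{monodromy module} is a finite-dimensional graded $E$-vector space $D=\bigoplus_{\delta\in X}D_\delta$ equipped with
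\begin{itemize}
\item endomorphisms $N_j$ and $N_j'$ of degrees $\delta_j$ and $\chi\delta_j^{-1}$, for $j\in J$;
\item endomorphisms $\nu_\tau$, for $\tau\in\Sigma$, whose component $\nu_{\tau,\delta}$ of degree $\delta$ is zero unless $\tau\in\Sigma(\delta)$.
\end{itemize}
We require that all sufficiently long products of the $N_j,N_j',\nu_{\tau,\delta}$ vanish, and that
\begin{equation}\label{rel}\tag{$\ast$}
\sum_{\tau\in\Sigma}\nu_{\tau,\chi}=\sum_{j\in J}[N_j,N_j'].
\end{equation}
The module is \emph{filtered} if we are given $\nu_\tau$-stable subspaces $\Fil^\alpha_\tau D$, for $\tau\in\Sigma$ and $\alpha\in E$, such that $(\Fil_\tau^{\alpha+k}D)_{k\in\Z}$ is a decreasing, exhaustive and separated filtration of the sum of the $D_\delta$ with $h_\tau(\delta)=\alpha\bmod\Z$. We then set
\[ t_N(D)=\sum_\delta t_N(\delta)\dim D_\delta,\qquad t_H(D)=\sum_{\tau,\alpha}\alpha\dim(\Fil_\tau^\alpha D/\Fil_\tau^{\alpha+1}D). \]
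The difference $t_N(D)-t_H(D)$ is a rational number. We call $D$ \emph{weakly admissible} if this difference is zero for $D$, and non-negative for every graded subspace stable under the operators, with the induced filtrations.
\end{defin*}

For degree reasons, only finitely many operators are non-zero on a given module. On a tensor product the operators act by the Leibniz rule. Our two main results are the following.

\begin{mainthm}[Proposition \ref{admissible} and Theorem \ref{structure}]\label{intring}
There is a reduced $E$-algebra $\bB_\tri$ with an action of $G_K$, containing $\bB_e=\bB_\cris^{\varphi=1}$, $K^{\mathrm{ab}}$ and $t$, with the following properties.
\begin{enumerate}
\item One has $\bB_\tri^{G_K}=E$. For an $E$-linear representation $V$ of $G_K$ let $\bD_\tri(V)=(\bB_\tri\otimes_EV)^{G_K}$. The map $\bB_\tri\otimes_E\bD_\tri(V)\to\bB_\tri\otimes_EV$ is injective, and it is bijective if and only if $V$ is trianguline.
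\item Let $\bB_0\subset\bB_\tri$ be the subring spanned by the periods of the $B$-pairs of rank 1. Then $\bB_\tri$ is a polynomial algebra over $\bB_0$. Its variables are indexed by the Lyndon words in an alphabet with $d$ letters for each $\delta\neq1$ in $X$, and $d+1$ letters for $\delta=1$.
\end{enumerate}
\end{mainthm}

\begin{mainthm}[Theorem \ref{main}]\label{intmain}
The ring $\bB_\tri$ admits an $X$-grading, derivations $N_j,N_j',\nu_\tau$ and filtrations $\Fil_\tau^\bullet$, all compatible with the action of $G_K$, for which $\bD_\tri$ is an exact tensor equivalence
\[ \{\text{trianguline representations of }G_K\}\xrightarrow{\ \sim\ }\{\text{weakly admissible filtered monodromy modules}\}. \]
\end{mainthm}

The structures in Theorem \ref{intmain} depend on choices. We obtain them by a convergent process and give no closed formula for them. The target category, however, is described by the character group of $K^\times$ alone. The de Rham representations correspond to the modules with integral weights and $\nu_\tau=0$ for all $\tau$. For these, \eqref{rel} reduces to the commutation of the monodromy with the unipotent part of Frobenius, and we find objects of the same shape as in Theorem \ref{intCF} (Remark \ref{examples}).

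We now outline the proof and the organization of the paper. The main step is a statement about $B$-pairs of arbitrary slopes.

\begin{mainthm}[Theorem \ref{pairs}]\label{intpairs}
The category of triangulable $\bB_e\otimes_{\Q_p}E$-representations of $G_K$ is tensor equivalent to that of monodromy modules. The category of triangulable $B$-pairs is tensor equivalent to that of filtered monodromy modules.
\end{mainthm}

Section \ref{sectann} deals with Tannakian categories whose simple objects are invertible. When $\Ext^1$ is right exact, the unipotent radical of the fundamental group is free. This principle is familiar from mixed Tate motives \cite{DG05}. In Section \ref{secpairs} we check that it applies to triangulable $B$-pairs once their de Rham lattices are forgotten. The lattices can be recovered from filtrations stable under Fontaine's operators $\nu_\tau$ \cite{Fon04,BHS19}. What remains is to locate the $\nu_\tau$ inside the free Lie algebra, and this is done in Section \ref{secrel}. All of their homogeneous components but one can be taken as free generators. Tate duality shows that the last one is given by a Lie series whose quadratic term is non-degenerate in the remaining generators. We remove the higher terms by successive changes of variables, as in the classification of Demushkin groups \cite{Lab67}. The period ring is constructed in Section \ref{secring}.

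Section \ref{secdef} contains an application. Breuil, Hellmann and Schraen \cite{BHS19} gave an algebraic local model for the deformations of a triangulated representation with distinct integral weights and generic parameter. Their work was extended in \cite{Wu21,Qia25,CMQ26}, in each case under some regularity condition. Theorem \ref{intmain} gives a model with no condition at all.

\begin{mainthm}[Theorem \ref{deform}]
Let $V$ be any trianguline representation. The deformation groupoid of $V$ is the quotient of the completion of an explicit $E$-scheme of finite type by the formal group of a product of general linear groups. The same holds for the deformations of $V$ together with a triangulation of $\bB_e\otimes_{\Q_p}V$.
\end{mainthm}

\subsection*{Notation and terminology}
The group $G_K$ acts trivially on $E$. A representation or a $B$-pair with coefficients in $E$ is one that comes by extension of scalars from a finite extension of $\Q_p$. In particular we do not distinguish between triangulable and split triangulable objects. We normalize $v_p(p)=1$, and we let uniformizers correspond to geometric Frobenius elements. The cyclotomic character $\chi_\cyc$ is then $\Nm_{K/\Q_p}|\Nm_{K/\Q_p}|_p$, and its weights are $-1$. The group $X$ is written multiplicatively: an endomorphism of a graded space has \emph{degree} $\delta$ if it maps $D_\gamma$ to $D_{\delta\gamma}$ for all $\gamma$. The unit object of a tensor category is $\one$.

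\tableofcontents

\section{Tannakian categories with invertible simple objects}\label{sectann}

Let $\cT$ be a Tannakian category over $E$ with a fiber functor $\omega$. Assume that every simple object of $\cT$ has dimension 1. In this section $X$ denotes the group of isomorphism classes of simple objects. We also assume that $\Ext^1_\cT(\one,\delta)$ is finite-dimensional for every $\delta\in X$.

Let $\Pi$ be the fundamental group of $(\cT,\omega)$. The semisimple objects form a Tannakian subcategory, whose fundamental group is the diagonalizable group $T$ with character group $X$. The kernel $U$ of $\Pi\to T$ acts trivially on all simple objects, so it is pro-unipotent. By the Levi decomposition for pro-algebraic groups in characteristic 0 \cite{HM69}, we can write $\Pi=U\rtimes T$, and every diagonalizable subgroup of $\Pi$ is conjugate under $U(E)$ to a subgroup of $T$. We fix such a decomposition. It gives a grading $\omega=\bigoplus_{\delta\in X}\omega_\delta$ compatible with tensor products.

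\begin{lemma}\label{frames}
Let $\omega'$ be another fiber functor over $E$, with a grading by an abelian group $Y$ compatible with tensor products. Let $h(\delta)\in Y$ be the degree of the line $\omega'(\delta)$. There is a tensor isomorphism $\omega\to\omega'$ that maps $\omega_\delta$ into $\omega'_{h(\delta)}$ for every $\delta$.
\end{lemma}

\begin{proof}
Any two fiber functors over an algebraically closed field are isomorphic, by a theorem of Deligne; see \cite{Wib22}. Through such an isomorphism, the grading of $\omega'$ becomes a homomorphism to $\Pi$ from the diagonalizable group with character group $Y$. After modifying the isomorphism by an element of $U(E)$, this homomorphism lands in $T$. It is then dual to a map $X\to Y$, and evaluation on the simple objects shows that this map is $h$.
\end{proof}

The Lie algebra $\fu$ of $U$ consists of the endomorphisms of $\omega$ that satisfy the Leibniz rule and vanish on the simple objects. It is the inverse limit of its images in the $\End(\omega(W))$, which are graded nilpotent Lie algebras of finite dimension. Hence $\fu=\prod_\delta\fu_\delta$ is linearly compact. Let $\fu=\fu^1\supset\fu^2\supset\cdots$ be the closures of the terms of its lower central series. The ideal $\fu^n$ acts by zero on objects of dimension at most $n$.

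Let $M$ be an extension of $\one$ by a simple object $W$ of class $\delta$. Fix a basis $e_1$ of $\omega(W)$ and a lift $e_0\in\omega_1(M)$ of $1\in\omega(\one)$, and define a linear form $\lambda_M$ on $\fu$ by $ue_0=\lambda_M(u)e_1$. It is continuous, and it vanishes on $\fu^2$ and on $\fu_\gamma$ for $\gamma\neq\delta$. Conversely, such a form defines a representation of $U\rtimes T$ on $Ee_0\oplus Ee_1$. Thus $M\mapsto\lambda_M$ is an isomorphism of finite-dimensional spaces
\begin{equation}\label{extdual}
\Ext^1_\cT(\one,W)\xrightarrow{\ \sim\ }\big((\fu/\fu^2)_\delta\big)^\vee.
\end{equation}

\begin{defin}
An \emph{alphabet} is a family $\cG$ of homogeneous elements of $\fu$, called \emph{letters}, such that for every $\delta$ the letters of degree $\delta$ map to a basis of $(\fu/\fu^2)_\delta$.

We denote by $\cN(\cG)$ the category of finite-dimensional $X$-graded $E$-vector spaces equipped with one endomorphism of degree $\deg g$ for each $g\in\cG$, such that all sufficiently long products of these endomorphisms vanish. It is a Tannakian category for the Leibniz rule.
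\end{defin}

There are finitely many letters of each degree, so all but finitely many letters vanish on a given object.

\begin{prop}\label{free}
Assume that $\Ext^1_\cT(\one,-)$ preserves surjections. Then for every alphabet $\cG$ the functor $\Phi\colon\cT\to\cN(\cG)$ induced by $\omega$ is a tensor equivalence.
\end{prop}

\begin{proof}
The functor $\Phi$ is exact and compatible with tensor products. In a non-zero object of $\cN(\cG)$ the common kernel of the letters is graded and non-zero. So the simple objects of $\cN(\cG)$ are the graded lines, and $\Phi$ is bijective on classes of simple objects.

Write $H^0$ and $H^1$ for $\Hom(\one,-)$ and $\Ext^1(\one,-)$ in either category. We show by induction on $\dim W$ that $H^i(W)\to H^i(\Phi W)$ is bijective for $i=0,1$. Let $W$ be simple of class $\delta$. The case $i=0$ is clear. An extension of $\one$ by $\Phi W$ is given by one scalar for each letter of degree $\delta$, so the case $i=1$ is \eqref{extdual}. If $W$ is not simple, choose an exact sequence $0\to W'\to W\to W''\to0$ with non-zero ends. By assumption the sequence
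\[ 0\to H^0(W')\to H^0(W)\to H^0(W'')\to H^1(W')\to H^1(W)\to H^1(W'')\to0 \]
is exact. Since $H^1(W'')\cong H^1(\Phi W'')$, the corresponding sequence in $\cN(\cG)$ is also exact on the right. The five lemma completes the induction.

Applying this to $W_1^\vee\otimes W_2$, we see that $\Phi$ is bijective on $\Hom(W_1,W_2)$ and on $\Ext^1(W_1,W_2)$. Hence it is fully faithful, and its essential image is stable under extensions. As this image contains the simple objects, $\Phi$ is an equivalence.
\end{proof}

\section{Triangulable \texorpdfstring{$B$}{B}-pairs up to modification}\label{secpairs}

\subsection{Reminders on \texorpdfstring{$B$}{B}-pairs}

Put $\bB_{e,E}=\bB_e\otimes_{\Q_p}E$, $\bB^+_{\dR,\tau}=\bB_\dR^+\otimes_{K,\tau}E$ and $\bB_{\dR,\tau}=\bB^+_{\dR,\tau}[1/t]$. A $B$-pair $W$ \cite{Ber08,Nak09} consists of a finite free $\bB_{e,E}$-module $W_e$ with a continuous semilinear action of $G_K$ and, for each $\tau\in\Sigma$, a $G_K$-stable $\bB^+_{\dR,\tau}$-lattice $W_\tau^+$ in $W_\tau=\bB_{\dR,\tau}\otimes_{\bB_{e,E}}W_e$. We write $t^kW$ for the $B$-pair $(W_e,(t^kW^+_\tau)_\tau)$, and $W(V)$ for the $B$-pair attached to a representation $V$. The \emph{$\tau$-weights} of $W$ are the Hodge--Tate--Sen weights of $W_\tau^+/tW_\tau^+$. Passing from $W$ to $t^{-1}W$ adds 1 to all weights. We use the following facts.

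\begin{enumerate}[label=(B\arabic*)]
\item\label{Bsub} Every $G_K$-stable submodule of $W_e$ is free, with free quotient. The $B$-pair $W$ is triangulable if and only if $W_e$ has a complete flag of stable submodules, and this property passes to subquotients and extensions \cite[Lemma 1.10]{Nak09}, \cite[Proposition 2.8, Corollary 3.2, Proposition 3.3]{BDM21}.

\item\label{Brank} The $B$-pairs of rank 1 are the $W(\eta)$, for continuous characters $\eta\colon K^\times\to E^\times$. The character $\eta$ is unique, $W(\eta\eta')=W(\eta)\otimes W(\eta')$, the $\tau$-weight of $W(\eta)$ is $h_\tau(\eta)$, and multiplying the lattice at $\tau$ by $t$ multiplies $\eta$ by $x\mapsto\tau(x)$ \cite[Theorem 1.45]{Nak09}, \cite[\S 6.2]{KPX14}.

\item\label{Bcoh} A $B$-pair has finite-dimensional cohomology groups $H^i(W)$, $0\le i\le2$, with $H^0(W)=\Hom(\one,W)$ and $H^1(W)=\Ext^1(\one,W)$. Their Euler characteristic is $-d\cdot\mathrm{rk}\,W$, and the cup product
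\[ H^i(W)\times H^{2-i}(W^\vee\otimes W(\chi_\cyc))\to H^2(W(\chi_\cyc))\cong E \]
is perfect \cite{Liu08}, \cite[Appendix]{Nak13}. In rank 1, the groups $H^0$ and $H^2$ have dimension at most 1. One has $H^0(W(\eta))\neq0$ if and only if $\eta$ has class $1$ in $X$ and all its weights are $\ge0$. One has $H^2(W(\eta))\neq0$ if and only if $\eta$ has class $\chi$ and all its weights are $<0$ \cite[Proposition 6.2.8]{KPX14}.

\item\label{Bslope} Put $s(W)=v_p(\eta(p))$, where $\det W=W(\eta)$. The exact tensor functor $V\mapsto W(V)$ is fully faithful. Its essential image is stable under extensions, and consists of the $W$ such that $s(W)=0$ and $s(W')\ge0$ for all saturated sub-$B$-pairs $W'$. This follows from \cite{Ber08} and Kedlaya's slope filtration theorem \cite[Theorem 6.10]{Ked04}.
\end{enumerate}

The groups $H^i(W)$ are the continuous $G_K$-hypercohomology of $W_e\oplus\bigoplus_\tau W_\tau^+\to\bigoplus_\tau W_\tau$. Suppose that $W\subset W'$ and $W_e=W'_e$, and put $Q=\bigoplus_\tau W'^{+}_\tau/W_\tau^+$. We get a long exact sequence
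\begin{equation}\label{les}
\cdots\to H^0(G_K,Q)\to H^1(W)\to H^1(W')\to H^1(G_K,Q)\to H^2(W)\to H^2(W')\to\cdots.
\end{equation}
If $W$ has rank 1, the theorems of Tate and Sen show that $W_\tau^+/tW_\tau^+$ has no cohomology unless the $\tau$-weight of $W$ is 0. In that case its $H^0$ and $H^1$ have dimension 1 over $E$, and its higher cohomology vanishes.

\begin{defin}
From now on, $\cT$ is the category whose objects are the triangulable $B$-pairs and whose morphisms $W\to W'$ are all the $G_K$-equivariant $\bB_{e,E}$-linear maps $W_e\to W'_e$.
\end{defin}

Thus $\cT$ is the category of triangulable $\bB_{e,E}$-representations. By \ref{Bsub} it is an abelian rigid tensor category. We have $\Hom_\cT(\one,W)=\bigcup_kH^0(t^{-k}W)$. It follows from \ref{Brank} and \ref{Bcoh} that $\End_\cT(\one)=E$, and that the group of classes of simple objects is the group $X$ of the introduction.

\subsection{Fiber functors and lattices}

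Choose a homomorphism $\Exp\colon E\to E^\times$ that agrees with the exponential near 0. This is possible because $E^\times$ is divisible. For $\alpha\in E$, the character $\psi_\alpha=\Exp(\alpha\log\chi_\cyc)$ of $G_K$ is continuous, with weights $-\alpha$. Fix $\tau\in\Sigma$. The character $\chi_\cyc\psi_1^{-1}$ has finite order, so by Hilbert's Theorem 90 it gives the action of $G_K$ on some unit $c$ of $\overline K\otimes_{K,\tau}E\subset\bB^+_{\dR,\tau}$. We set
\[ \bB_\tau=\bB_{\dR,\tau}[\log t][z^\alpha:\alpha\in E]\big/(cz^1-t). \]
Here $\log t$ is a variable with $g(\log t)=\log t+\log\chi_\cyc(g)$, and the $z^\alpha$ are the basis of the group algebra of $(E,+)$, with $g(z^\alpha)=\psi_\alpha(g)z^\alpha$.

The ring $\bB_\tau$ is graded by $E/\Z$, and its piece of degree $\alpha\bmod\Z$ is free over $\bB_{\dR,\tau}[\log t]$ with basis $z^\alpha$. It is reduced, since it is a union of rings obtained from a reduced $\Q$-algebra by adjoining invertible variables and roots of units. We equip it with the derivation $\nu=-\partial/\partial\log t$ and the subspaces $\Fil^\alpha\bB_\tau=z^\alpha\bB^+_{\dR,\tau}[\log t]$. For a $B$-pair $W$, not necessarily triangulable, put
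\[ \omega_\tau(W)=(\bB_\tau\otimes_{\bB_{e,E}}W_e)^{G_K},\qquad\Fil^\alpha\omega_\tau(W)=(\Fil^\alpha\bB_\tau\otimes_{\bB^+_{\dR,\tau}}W_\tau^+)^{G_K}. \]
The space $\omega_\tau(W)$ is graded by $E/\Z$, and $\nu$ acts on it preserving the grading. By a \emph{filtration} of an $E/\Z$-graded space we mean a family $(\Fil^\alpha)_{\alpha\in E}$ such that $(\Fil^{\alpha+k})_{k\in\Z}$ is a decreasing, exhaustive and separated filtration of the piece of degree $\alpha\bmod\Z$.

\begin{prop}\label{local}
Let $W$ be a $B$-pair.
\begin{enumerate}
\item The map $\bB_\tau\otimes_E\omega_\tau(W)\to\bB_\tau\otimes_{\bB_{e,E}}W_e$ is bijective, and $\nu$ is nilpotent on $\omega_\tau(W)$.
\item The dimension of $\Fil^\alpha\omega_\tau(W)/\Fil^{\alpha+1}\omega_\tau(W)$ is the multiplicity of $\alpha$ as a $\tau$-weight of $W$.
\item The construction $W_\tau^+\mapsto\Fil^\bullet$ is a bijection from the $G_K$-stable lattices in $W_\tau$ to the $\nu$-stable filtrations of $\omega_\tau(W)$.
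\end{enumerate}
\end{prop}

\begin{proof}
The statements only involve $W_\tau^+$. Suppose that its weights are integers. Then $W_\tau$ is almost de Rham. For the functor $\bD_\pdR=(\bB_\dR[\log t]\otimes-)^{G_K}$, the three statements are proved in \cite[\S 3]{Fon04} and \cite[\S\S 3.1--3.2, in particular Lemma 3.2.1]{BHS19}. The bijection in (iii) commutes with automorphisms of $W_\tau$, so it respects stability under the coefficient field.

In general, \cite[\S 3]{Fon04} descends $W_\tau^+$ functorially to a finite free $K(\mu_{p^\infty})[[t]]$-module $M$. On it the Lie algebra of $\mathrm{Gal}(K(\mu_{p^\infty})/K)$ acts by an operator $\nabla$ that commutes with the Galois action, lifts the Sen operator, and satisfies $\nabla t=t(\nabla+1)$. The quotient $M/t^kM$ is killed by a product of factors $\nabla+h-i$, where $h$ is a $\tau$-weight and $0\le i<k$. Group the generalized eigenspaces according to the class of $h$ in $E/\Z$, and let $k$ tend to infinity. This gives a $G_K$-stable decomposition $W_\tau^+=\bigoplus_{a\in E/\Z}W^+_{\tau,a}$, in which $W^+_{\tau,a}$ has its weights in $a$.

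If a lattice has no integral weight, then it has no non-zero invariants after inverting $t$, by Tate and Sen. It still has none after adjoining $\log t$, as one sees on leading coefficients. This has two consequences. First, the decomposition $W_\tau=\bigoplus_aW^+_{\tau,a}[1/t]$ does not depend on the lattice. Second, for $\alpha\in a$ the piece of degree $a$ of $\omega_\tau(W)$ is $\bD_\pdR(W^+_{\tau,a}[1/t]\otimes\psi_\alpha)$. Since $W^+_{\tau,a}\otimes\psi_\alpha$ has integral weights, we are reduced to the first case.
\end{proof}

\begin{rem}\label{localrem}
We record three consequences.
\begin{enumerate}
\item Exact sequences in $\cT$ are split as sequences of modules. So by Proposition \ref{local}(i), $\omega_\tau$ is a fiber functor on $\cT$. Its grading is compatible with tensor products, and $\nu$ satisfies the Leibniz rule.
\item The functors $\Fil^\alpha\omega_\tau$ are exact on short exact sequences of $B$-pairs, and the filtration on a tensor product is the tensor product of the filtrations. Indeed left exactness and the inclusion $\Fil^\alpha\otimes\Fil^\beta\subset\Fil^{\alpha+\beta}$ are clear, and Proposition \ref{local}(ii) gives the required equalities of dimensions.
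\item An equivariant map $f\colon W_e\to W'_e$ respects the lattices at $\tau$ if and only if $\omega_\tau(f)$ respects the filtrations. To see this, apply Proposition \ref{local}(iii) to the lattice of $W\oplus W'$ and to its image under the automorphism $(w,w')\mapsto(w,w'+f(w))$.
\end{enumerate}
\end{rem}

\subsection{Extensions}

We call a $B$-pair of rank 1 and class $\delta$ \emph{non-negative} if its $\tau$-weight is $\ge0$ for every $\tau\in\Sigma(\delta)$. Every class in $X$ has a non-negative representative.

\begin{lemma}\label{ext}
The functor $\Ext^1_\cT(\one,-)$ preserves surjections. If $W$ is non-negative of class $\delta$, then $H^1(W)\to\Ext^1_\cT(\one,W)$ is bijective. The dimension of this space is $d+1$ if $\delta=1$, and $d$ otherwise.
\end{lemma}

\begin{proof}
We first check that, for every $W$ in $\cT$,
\begin{equation}\label{colim}
\Ext^1_\cT(\one,W)=\varinjlim_kH^1(t^{-k}W).
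\end{equation}
Let $M$ be an extension of $\one$ by $W$ in $\cT$. By Proposition \ref{local}(iii), the image of $M_\tau^+$ in $\bB_{\dR,\tau}$ is $t^n\bB^+_{\dR,\tau}$ for some $n$. We rescale $M_\tau^+$ so that $n=0$. For $k\gg0$, the lattices $M_\tau^++t^{-k}W_\tau^+$ make $M$ an extension of $B$-pairs of $\one$ by $t^{-k}W$. If $M$ splits in $\cT$, then an invariant lift of $1$ lies in these lattices for $k\gg0$, and it splits the extension of $B$-pairs. This proves \eqref{colim}.

An exact sequence $0\to W'\to W\to W''\to0$ in $\cT$ becomes an exact sequence of $B$-pairs when $W'$ and $W''$ are given the induced lattices. By \ref{Bcoh} and induction on the rank, $H^2(t^{-k}W')=0$ for $k\gg0$. Together with \eqref{colim} this gives the first statement.

Let $W$ be non-negative. No weight of $t^{-k}W$ is zero for $k\ge1$, so by \eqref{les} the transition maps in \eqref{colim} are bijective. By \ref{Bcoh} we have $H^2(W)=0$, while $H^0(W)\neq0$ exactly when $\delta=1$. The dimension now follows from the Euler characteristic.
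\end{proof}

\begin{lemma}\label{nuzero}
Let $W$ be a $B$-pair of rank 1 whose $\tau$-weight is not a non-negative integer. Then $\nu=0$ on $\omega_\tau(M)$ for every extension of $B$-pairs $0\to W\to M\to\one\to0$.
\end{lemma}

\begin{proof}
The line $\omega_\tau(W)$ is $\nu$-stable. By the assumption on the weight, $\Fil^0\omega_\tau(W)=0$. So Remark \ref{localrem}(ii) shows that $\Fil^0\omega_\tau(M)$ is a complementary line, and it is $\nu$-stable too. Since $\nu$ is nilpotent, it vanishes.
\end{proof}

\begin{prop}\label{codim}
Let $\delta\in X$ and $S\subset\Sigma(\delta)$. Let $H_S\subset\Ext^1_\cT(\one,\delta)$ be the set of extensions $M$ such that $\nu=0$ on $\omega_\tau(M)$ for all $\tau\in S$. Then $H_S$ is a subspace of codimension $|S|$, except when $\delta=\chi$ and $S=\Sigma$, in which case its codimension is $d-1$.
\end{prop}

\begin{proof}
Let $W'$ be a non-negative representative of $\delta$. Shrink its lattices at the $\tau\in S$ to obtain $W\subset W'$ with $\tau$-weight $-1$ for all $\tau\in S$. We claim that $H_S$ is the image of $H^1(W)$ in $H^1(W')=\Ext^1_\cT(\one,\delta)$.

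The image lies in $H_S$ by Lemma \ref{nuzero}. Conversely, let $M$ be an extension of $B$-pairs of $\one$ by $W'$ whose class lies in $H_S$. For $\tau\in S$, every filtration of $\omega_\tau(M)$ is $\nu$-stable. Choose one with jumps $-1$ and $0$, such that $\Fil^0$ is a complement to $\omega_\tau(W')$, and replace $M_\tau^+$ with the corresponding lattice. By Proposition \ref{local}(iii) and Remark \ref{localrem}(ii), the new $B$-pair is an extension of $\one$ by $W$. This proves the claim.

In \eqref{les}, the module $Q$ has exactly one graded piece of weight 0 for each $\tau\in S$. Hence $H^1(G_K,Q)$ has dimension $|S|$. As $H^2(W')=0$, the codimension of $H_S$ is $|S|-\dim H^2(W)$. By \ref{Bcoh}, $H^2(W)$ is non-zero exactly when $\delta=\chi$ and $S=\Sigma$.
\end{proof}

\section{The quadratic relation}\label{secrel}

Fix $\tau_0\in\Sigma$. We apply Section \ref{sectann} to $\cT$ and $\omega=\omega_{\tau_0}$. Its hypotheses, including that of Proposition \ref{free}, hold by Lemma \ref{ext}.

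A \emph{frame} is a family $\iota$ of tensor isomorphisms $\iota_\tau\colon\omega\to\omega_\tau$, for $\tau\in\Sigma$, such that $\iota_\tau$ maps $\omega_\delta$ into the piece of degree $h_\tau(\delta)$. Frames exist by Lemma \ref{frames}. A frame gives elements $\nu_\tau=\iota_\tau^{-1}\nu\iota_\tau$ of $\fu$. Since $\nu$ preserves the $E/\Z$-grading, the component $\nu_{\tau,\delta}\in\fu_\delta$ vanishes unless $\tau\in\Sigma(\delta)$. We write
\[ \rho_\iota=\sum_{\tau\in\Sigma}\nu_{\tau,\chi},\qquad\cG_\iota=\big(\nu_{\tau,\delta}\ :\ \delta\in X,\ \tau\in\Sigma(\delta),\ (\tau,\delta)\neq(\tau_0,\chi)\big). \]

\begin{thm}\label{normal}
There exist a frame $\iota$ and elements $N_j,N_j'\in\fu$ of degrees $\delta_j$ and $\chi\delta_j^{-1}$, for $j\in J$, such that $\cG_\iota\cup(N_j,N'_j)_{j\in J}$ is an alphabet and
\[ \rho_\iota=\sum_{j\in J}[N_j,N_j']. \]
\end{thm}

We treat in turn the linear, quadratic and higher terms of $\rho_\iota$.

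\subsection{The linear and quadratic terms}

\begin{lemma}\label{linear}
There is a frame $\iota$ with $\rho_\iota\in\fu^2$. The family $\cG_\iota$ can be completed to an alphabet by adding $m(\delta)$ letters of each degree $\delta$.
\end{lemma}

\begin{proof}
Start with any frame. Under \eqref{extdual}, the space $H_S$ of Proposition \ref{codim} is the annihilator of the $\nu_{\tau,\delta}$ with $\tau\in S$. So for $\delta\neq\chi$ the $\nu_{\tau,\delta}$ with $\tau\in\Sigma(\delta)$ are linearly independent modulo $\fu^2$. The $d$ elements $\nu_{\tau,\chi}$ are dependent modulo $\fu^2$, but any $d-1$ of them are independent. Therefore $\sum_\tau c_\tau\nu_{\tau,\chi}\in\fu^2$ for some scalars $c_\tau$, all non-zero.

The class $\chi$ has infinite order in $X$, so $\chi\colon T(E)\to E^\times$ is surjective. By composing $\iota_\tau$ with a suitable element of $T(E)$ we can multiply $\nu_{\tau,\chi}$ by $c_\tau$. This gives the required frame. The number of missing letters is obtained by subtracting from the dimensions in Lemma \ref{ext}.
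\end{proof}

Fix a frame as in Lemma \ref{linear}, and let $(n_i)_{i\in I}$ be the added letters. Apply Lemma \ref{bracket} to $\rho_\iota$ with $n=1$, and expand the resulting elements in the alphabet modulo $\fu^2$. We get
\begin{equation}\label{expansion}
\rho_\iota\equiv\frac12\sum_{i,k\in I}q_{ik}[n_i,n_k]+\sum_{\nu_{\tau,\delta}\in\cG_\iota}[\nu_{\tau,\delta},c_{\tau,\delta}]\pmod{\fu^3}.
\end{equation}
Here $c_{\tau,\delta}\in\fu_{\chi\delta^{-1}}$, and $(q_{ik})$ is an alternating matrix with $q_{ik}=0$ unless $\deg n_i\cdot\deg n_k=\chi$.

\begin{lemma}\label{quadratic}
For every $\delta\in X$, the square block of $(q_{ik})$ defined by $\deg n_k=\delta$ and $\deg n_i=\chi\delta^{-1}$ is invertible.
\end{lemma}

\begin{proof}
Suppose not. Then there are scalars $(a_k)_{k\in I}$, not all zero and supported in degree $\delta$, with $\sum_kq_{ik}a_k=0$ for all $i\in I$. Let $W$ be a non-negative representative of $\delta$, and let $e_1$ be a basis of $\omega(W)$. By \eqref{extdual} and Lemma \ref{ext}, there is a unique class $a\in H^1(W)$ whose linear form sends $n_k$ to $a_k$ and vanishes on $\cG_\iota$. This class is non-zero.

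By Tate duality, there is $b\in H^1(W^\vee\otimes W(\chi_\cyc))$ with $a\cup b\neq0$. Tensoring the extension $b$ with $W$ gives an exact sequence of $B$-pairs
\[ 0\to W(\chi_\cyc)\to M'\to W\to0. \]
Its connecting map $H^1(W)\to H^2(W(\chi_\cyc))$ is the cup product with $b$, up to sign. So $a$ does not lift to $H^1(M')$. We reach a contradiction by constructing a lift.

No weight of $W^\vee\otimes W(\chi_\cyc)$ is a non-negative integer. By Lemma \ref{nuzero}, all the $\nu_\tau$ vanish on $\omega(M')$. Lift $e_1$ to an element of $\omega_\delta(M')$, still denoted by $e_1$. Form the graded space $\omega(M')\oplus Ee_0$, with $e_0$ of degree 1, and extend the action of the letters to it by
\[ n_ke_0=a_ke_1\quad(k\in I),\qquad ge_0=0\quad(g\in\cG_\iota). \]
By Proposition \ref{free}, this space is $\omega(M)$ for an extension $M$ of $\one$ by $M'$ in $\cT$. By construction, the image of $M$ in $\Ext^1_\cT(\one,W)$ is $a$.

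The elements of $\cG_\iota$ vanish on $\omega(M)$, and so does $\fu^3$, because $M$ has rank 3. Hence \eqref{expansion} gives
\[ \nu_{\tau_0,\chi}\,e_0=\rho_\iota e_0=\sum_{i,k}q_{ik}n_in_ke_0=\sum_i\Big(\sum_kq_{ik}a_k\Big)n_ie_1=0. \]
Thus every $\nu_\tau$ vanishes on $\omega(M)$, and every filtration of $\omega_\tau(M)$ comes from a lattice. Take the direct sum of the filtration of $\omega_\tau(M')$ and of the filtration of $E\iota_\tau(e_0)$ with jump $0$. The corresponding lattices make $M$ an extension of $B$-pairs of $\one$ by $M'$. Its class in $H^1(M')$ maps to $a$, since $H^1(W)\to\Ext^1_\cT(\one,W)$ is injective.
\end{proof}

\subsection{Proof of Theorem \ref{normal}}

We first make a linear change of the $n_i$ in each degree. For each unordered pair $\{\delta,\chi\delta^{-1}\}$ with $\delta^2\neq\chi$, we keep the $n_i$ of degree $\delta$, and we replace the $n_k$ of degree $\chi\delta^{-1}$ with the elements $\sum_kq_{ik}n_k$. If $\delta^2=\chi$, the block of Lemma \ref{quadratic} is alternating and invertible, so it has even size and we choose a symplectic basis. Using $[n,n']=[n',-n]$ to match the labels, we obtain letters $N_j,N_j'$ of the prescribed degrees such that the first sum in \eqref{expansion}, with its factor $\frac12$, equals $\sum_j[N_j,N_j']$.

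Suppose now that for some $n\ge1$ we have a frame $\iota$ and an alphabet $\cG_\iota\cup(N_j,N_j')_j$ such that
\begin{equation}\label{step}
\rho_\iota-\sum_j[N_j,N_j']\equiv\sum_j\big([a_j,N_j']+[N_j,a_j']\big)+\sum_{\nu_{\tau,\delta}\in\cG_\iota}[\nu_{\tau,\delta},c_{\tau,\delta}]\pmod{\fu^{n+2}},
\end{equation}
where $a_j,a_j',c_{\tau,\delta}\in\fu^n$ have degrees $\delta_j,\chi\delta_j^{-1},\chi\delta^{-1}$, and where $a_j=a_j'=0$ if $n=1$. We have just achieved this for $n=1$.

Put $c_\tau=\sum_\delta c_{\tau,\delta}\in\fu^n$. All of its components have degree in the kernel of $h_\tau$, because $h_\tau(\chi)=0$ and $\tau\in\Sigma(\delta)$. Hence $(\iota_\tau\circ\exp(-c_\tau))_\tau$ is again a frame. Passing to this frame replaces $\nu_\tau$ with
\[ \exp(\mathrm{ad}\,c_\tau)(\nu_\tau)\equiv\nu_\tau+[c_\tau,\nu_\tau]\pmod{\fu^{2n+1}}. \]
As $2n+1\ge n+2$, it subtracts $\sum[\nu_{\tau,\delta},c_{\tau,\delta}]$ from $\rho_\iota$ modulo $\fu^{n+2}$. We also replace $N_j$ with $N_j+a_j$ and $N_j'$ with $N_j'+a_j'$. The brackets $[a_j,a_j']$ vanish if $n=1$, and they lie in $\fu^{2n}\subset\fu^{n+2}$ if $n\ge2$. So for the new data the left-hand side of \eqref{step} belongs to $\fu^{n+2}$. No letter has changed modulo $\fu^2$, so we still have an alphabet. Lemma \ref{bracket} now gives \eqref{step} with $n+1$ in place of $n$.

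The $n$-th step changes nothing on objects of rank at most $n$. The frames and the letters therefore converge. The limit letters agree with the initial ones modulo $\fu^2$, so they form an alphabet, and the relation holds on every object. \qed

\subsection{Classification of triangulable \texorpdfstring{$B$}{B}-pairs}

We fix data as in Theorem \ref{normal} for the rest of the paper. For a triangulable $B$-pair $W$, let $D(W)$ be the monodromy module $\omega(W)$, with the filtrations $\Fil_\tau^\alpha D(W)=\iota_\tau^{-1}(\Fil^\alpha\omega_\tau(W))$.

\begin{thm}\label{pairs}\mbox{ }
\begin{enumerate}
\item The functor $\omega$ is a tensor equivalence from $\cT$ to the category of monodromy modules.
\item The functor $D$ is a tensor equivalence from the category of triangulable $B$-pairs to that of filtered monodromy modules. A short sequence of $B$-pairs is exact if and only if its image is exact on every $\Fil_\tau^\alpha$.
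\item One has $s(W)=t_N(D(W))-t_H(D(W))$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\cG$ be the alphabet of Theorem \ref{normal}. In a monodromy module, relation \eqref{rel} expresses $\nu_{\tau_0,\chi}$ as a linear combination of non-empty products of the operators indexed by $\cG$. Forgetting $\nu_{\tau_0,\chi}$ therefore identifies the category of monodromy modules with $\cN(\cG)$. So (i) follows from Proposition \ref{free}.

A triangulable $B$-pair is an object of $\cT$ together with a stable lattice at each $\tau$. Hence $D$ is essentially surjective by (i) and Proposition \ref{local}(iii), and fully faithful by (i) and Remark \ref{localrem}(iii). It is exact and compatible with tensor products by Remark \ref{localrem}(ii). The same remark shows that the induced lattices on a subobject or quotient correspond to the induced filtrations. This gives the converse statement about exactness.

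For (iii), write $\det W=W(\eta)$. The determinant of the graded space $D(W)$ has degree the class of $\eta$, so $t_N(D(W))=v_p(\eta(p))+\sum_\tau h_\tau(\eta)$. By Proposition \ref{local}(ii), $t_H(D(W))$ is the sum of all the weights of $W$, that is, $\sum_\tau h_\tau(\eta)$.
\end{proof}

\section{The ring of trianguline periods}\label{secring}

Write $\bB=\bB_{\tau_0}$. The kernel of $\bB_{e,E}\to\bB$ is a proper $G_K$-stable ideal, so it is zero by \ref{Bsub}. In this section $\Hom_{G_K}$ denotes the $G_K$-equivariant $\bB_{e,E}$-linear maps. With this notation, $\omega(W)=\Hom_{G_K}(W_e^\vee,\bB)$.

We call a submodule of $\bB$ \emph{triangulable} if it is the image of an element of $\Hom_{G_K}(W_e,\bB)$ for some triangulable $W$. By \ref{Bsub}, such a submodule is itself an object of $\cT$. Sums and products of two triangulable submodules are triangulable, because $\cT$ has direct sums and tensor products.

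\begin{defin}
The ring $\bB_\tri$ is the union of the triangulable submodules of $\bB$. For a $B$-pair $W$ we put $\bD_\tri(W)=(\bB_\tri\otimes_{\bB_{e,E}}W_e)^{G_K}$.
\end{defin}

The ring $\bB_\tri$ contains $\bB_{e,E}$ and the image of every equivariant map from a trianguline representation to $\bB$. In particular it contains $K^{\mathrm{ab}}$, $t$, $\log t$ and the periods of all semistable representations. For a representation $V$ we have $\bD_\tri(W(V))=(\bB_\tri\otimes_EV)^{G_K}$, in agreement with the introduction.

\begin{prop}\label{admissible}
The ring $\bB_\tri$ is reduced, and $\bB_\tri^{G_K}=E$. For every $B$-pair $W$, the map
\[ \bB_\tri\otimes_E\bD_\tri(W)\to\bB_\tri\otimes_{\bB_{e,E}}W_e \]
is injective. It is bijective if and only if $\dim_E\bD_\tri(W)=\mathrm{rk}\,W$, if and only if $W$ is triangulable. In that case $\bD_\tri(W)=\omega(W)$.
\end{prop}

\begin{proof}
The first two sentences follow from $\bB_\tri\subset\bB$ and Proposition \ref{local}(i).

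Let $W$ be triangulable. Then $\bD_\tri(W)=\omega(W)$ by definition. The matrix of a basis of $\omega(W)$ in a basis of $W_e$ has entries in $\bB_\tri$. Its inverse is the transpose of the analogous matrix for $W^\vee$, so it also has entries in $\bB_\tri$. Hence the map is bijective. Bijectivity in turn implies the equality of dimension and rank.

Suppose finally that $\dim_E\bD_\tri(W)=\mathrm{rk}\,W=r$. Then $\omega(W)$ has a basis $f_1,\ldots,f_r$ made of maps $W_e^\vee\to\bB_\tri$. Since $W_e^\vee$ is finitely generated, they all take values in one triangulable submodule $M$. By Proposition \ref{local}(i), their matrix lies in $\GL_r(\bB)$, so $(f_1,\ldots,f_r)\colon W_e^\vee\to M^r$ is injective. By \ref{Bsub}, $W^\vee$ is triangulable, and so is $W$.
\end{proof}

\begin{thm}\label{main}
There are an $X$-grading and $\bB_{e,E}$-linear derivations $N_j,N_j',\nu_\tau$ on $\bB_\tri$, and $\bB_{e,E}$-algebra maps $\iota_\tau\colon\bB_\tri\to\bB_\tau$, all compatible with the action of $G_K$, with the following property. Put $\Fil_\tau^\alpha\bB_\tri=\iota_\tau^{-1}(\Fil^\alpha\bB_\tau)$, and give $\bD_\tri(V)$ the induced structures. Then $\bD_\tri$ is an exact tensor equivalence from the category of trianguline representations of $G_K$ to that of weakly admissible filtered monodromy modules.
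\end{thm}

\begin{proof}
Let $R$ be a $\bB_{e,E}$-algebra with a semilinear action of $G_K$, and let
\[ \theta\colon\Hom_{G_K}(-,\bB_\tri)\to\Hom_{G_K}(-,R) \]
be a natural transformation of functors on $\cT$. Apply $\theta$ to the inclusions $M\subset\bB_\tri$ of the triangulable submodules. By naturality, the resulting maps glue to an equivariant linear map $\bB_\tri\to R$. Every map $W_e\to\bB_\tri$ factors through its image, so $\theta$ is composition with this map. Evaluating $\theta$ on the multiplication maps $M\otimes M'\to\bB_\tri$, we see that we get a map of algebras when $\theta$ is a tensor transformation, and a derivation when $R=\bB_\tri$ and $\theta$ satisfies the Leibniz rule.

We have $\Hom_{G_K}(W_e,\bB_\tri)=\omega(W^\vee)$ and $\Hom_{G_K}(W_e,\bB_\tau)=\omega_\tau(W^\vee)$. So we can take for $\theta$ the projectors onto the $\omega_\delta$, the elements $N_j,N_j',\nu_\tau$ of $\fu$, and the isomorphisms $\iota_\tau$. This defines the structures on $\bB_\tri$. By construction, $\bD_\tri(V)=D(W(V))$ as filtered monodromy modules for every trianguline $V$.

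Let $W$ be a triangulable $B$-pair. By Theorem \ref{pairs}, its saturated sub-$B$-pairs correspond to the submodules of $D(W)$ with the induced filtrations, and $s$ corresponds to $t_N-t_H$. By \ref{Bslope}, $W$ is of the form $W(V)$ exactly when $D(W)$ is weakly admissible. The theorem now follows from Theorem \ref{pairs}(ii) and the full faithfulness of $V\mapsto W(V)$.
\end{proof}

Let $\cG$ be the alphabet of Theorem \ref{normal}, with an arbitrary total order. By Lemma \ref{ext} it has $d+1$ letters of degree 1 and $d$ letters of every other degree. Let $\bB_0\subset\bB_\tri$ be the sum of the triangulable submodules of rank 1.

\begin{thm}\label{structure}
The ring $\bB_0$ is the direct sum of one $\bB_{e,E}$-representation of rank 1 for each class in $X$. The ring $\bB_\tri$ is a polynomial algebra over $\bB_0$, with variables indexed by the Lyndon words in $\cG$.
\end{thm}

\begin{proof}
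The ring $\bB_\tri$ is an algebra in the category of ind-objects of $\cT$. It represents the functor $W\mapsto\omega(W)^\vee$, and its multiplication corresponds to the tensor product of linear forms. So under the equivalence $\cT\cong\cN(\cG)$ it corresponds to the algebra $P$ of Lemma \ref{shuffle}, and $\bB_0$ corresponds to the socle $P_0$. Hence $\bB_\tri$ has an increasing, exhaustive algebra filtration that starts with $\bB_0$ and has graded ring $\bB_0\otimes_E\Sh(\cG)$.

By Radford's theorem \cite{Rad79}, the shuffle algebra $\Sh(\cG)$ is the polynomial algebra on the Lyndon words. For each Lyndon word $w$, choose a lift of $1\otimes w$ to $\bB_\tri$. We get a map to $\bB_\tri$ from a polynomial algebra over $\bB_0$. It is bijective on graded rings, hence bijective.
\end{proof}

\begin{rem}\label{examples}
We spell out some cases of Theorem \ref{main}. Label $J$ so that $0\in J$ and $\delta_0=1$.
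\begin{enumerate}
\item A trianguline representation is de Rham if and only if its weights are integers and all the $\nu_\tau$ vanish. The classes in $X$ with integral weights are uniquely represented by smooth characters, and among them only $1$ and $\chi$ have $m(\delta)\neq0$. So only $N_0$ and $N_0'$ remain, and \eqref{rel} says that they commute. These data amount to a Weil--Deligne representation on which the Weil group acts through $K^\times$. Here $N_0$ is the logarithm of the unipotent part of Frobenius and $N_0'$ is the monodromy.
\item Let $K=\Q_p$. For each $\delta$ of non-integral weight there is exactly one operator of degree $\delta$; call it $N_\delta$. Let $D=D_{\gamma_1}\oplus D_{\gamma_2}$ have dimension 2, with $\gamma_1\gamma_2^{-1}$ of non-integral weight. By nilpotency, at most one of the two operators between these lines is non-zero. A filtration amounts to a choice of characters $\eta_1,\eta_2$ in the classes $\gamma_1,\gamma_2$. If $D_{\gamma_2}\to D_{\gamma_1}$ is non-zero, weak admissibility means that $v_p(\eta_1(p))=-v_p(\eta_2(p))\ge0$. This agrees with \cite{Col08}.
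\item Still for $K=\Q_p$, let $\delta$ have non-integral weight, and let $D$ have a basis $e_0,e_1,e_2$ in degrees $1,\delta,\chi$. Suppose that $N_\delta e_0=e_1$ and $N_{\chi\delta^{-1}}e_1=e_2$ are the only non-zero matrix entries of the $N_j,N'_j$. Then \eqref{rel} forces $\nu e_0=\pm e_2$. So the jump of the filtration on $Ee_2$ cannot be smaller than the jump on $D/(Ee_1\oplus Ee_2)$. This is how the cup product obstruction appears at a non-regular parameter.
\end{enumerate}
\end{rem}

\section{Local models for deformations}\label{secdef}

Let $V$ be a trianguline representation and $D=\bD_\tri(V)$. We define an $E$-scheme $Z(D)$ as follows. For an $E$-algebra $A$, an $A$-point of $Z(D)$ consists of
\begin{itemize}
\item $A$-linear endomorphisms $N_j,N_j',\nu_\tau$ of the graded module $A\otimes_ED$ that satisfy \eqref{rel} and the conditions on degrees in the definition of a monodromy module;
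\item for each $\tau$, a $\nu_\tau$-stable filtration $\Fil^\bullet_\tau$ by direct summands of the same ranks as the $\Fil_\tau^\alpha D$.
\end{itemize}
We impose neither nilpotency nor weak admissibility. Only finitely many operators can be non-zero, so $Z(D)$ is a closed subscheme of the product of an affine space and of flag varieties. The group $G(D)=\prod_\delta\GL(D_\delta)$ acts on it, and $D$ itself defines a point of $Z(D)$.

Let $\cF$ be a complete flag of $G_K$-stable submodules of $W(V)_e$. It gives a complete flag of submodules of $D$. Let $Z(D,\cF)$ be the projective $Z(D)$-scheme of complete flags of graded direct summands of $A\otimes_ED$ that are stable under the operators. Then $(D,\cF)$ defines a point of $Z(D,\cF)$.

Now let $A$ be a local $E$-algebra of finite dimension. A deformation of $(V,\cF)$ to $A$ is a deformation $V_A$ of $V$, together with a flag of $G_K$-stable $A\otimes_E\bB_{e,E}$-submodules of $W(V_A)_e$ that lifts $\cF$ and has $A$-flat graded pieces. Below, a hat denotes the completion at the given point, or at the identity in the case of $G(D)$.

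\begin{thm}\label{deform}
The groupoid of deformations of $V$ is equivalent to $[\widehat{Z}(D)/\widehat G(D)]$. The groupoid of deformations of $(V,\cF)$ is equivalent to $[\widehat Z(D,\cF)/\widehat G(D)]$.
\end{thm}

\begin{proof}
Let $V_A$ be a deformation of $V$. As an $E$-linear representation it is a successive extension of copies of $V$, so it is trianguline. The algebra $A$ acts on $\bD_\tri(V_A)$ by functoriality. Let $F$ be one of the functors $\bD_\tri(-)_\delta$ or $\gr_\tau^\alpha\bD_\tri(-)$. It is exact and $E$-linear, so $F(V_A\otimes_AM)=F(V_A)\otimes_AM$ for every finite $A$-module $M$. Hence $F(V_A)$ is flat over $A$ and lifts $F(V)$. A choice of a graded isomorphism $\bD_\tri(V_A)\cong A\otimes_ED$ lifting the identity then gives a point of $\widehat Z(D)(A)$. These choices form a torsor under $\widehat G(D)(A)$. The resulting functor to the quotient groupoid is fully faithful by Theorem \ref{main}.

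Conversely, let $D_A$ be a point of $\widehat Z(D)(A)$. A composition series of $A$ exhibits $D_A$ as a successive extension of copies of $D$, and these extensions are exact on every $\Fil_\tau^\alpha$. In particular the nilpotency condition holds. By Theorem \ref{pairs}(ii), $D_A$ comes from a successive extension of copies of $W(V)$. By \ref{Bslope} this $B$-pair is $W(V_A)$ for a representation $V_A$, on which $A$ acts by full faithfulness.

Let $\fm$ be the maximal ideal of $A$. The map $D_A\to D$ gives a surjection $V_A/\fm V_A\to V$. It is an isomorphism, since $\bD_\tri(V_A/\fm V_A)=D_A/\fm D_A$ by exactness. As $\dim_EV_A=\dim_EA\cdot\dim_EV$, the module $V_A$ is free over $A$. This proves the first statement.

By Theorem \ref{pairs}(i), the $A$-stable subobjects of $W(V_A)$ in $\cT$ correspond to the graded $A$-submodules of $D_A$ that are stable under the operators. The functor $\omega$ is exact and faithful and commutes with $-\otimes_AM$. So it preserves and reflects $A$-flatness, and it commutes with reduction modulo $\fm$. This proves the second statement.
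\end{proof}

\begin{rem}
Let $\gamma_1,\ldots,\gamma_r\in X$ be the degrees of $D$, counted with multiplicity. Assume that the weights are integers, and that $\gamma_i\gamma_k^{-1}\notin\{1,\chi\}$ for $i\neq k$. Then \eqref{rel} is empty and the graded flag cannot move. Near its base point, $Z(D,\cF)$ is the product of an affine space of dimension $r$ and of the schemes of pairs $(\nu_\tau,\Fil_\tau^\bullet)$ such that $\nu_\tau$ preserves both $\Fil_\tau^\bullet$ and the fixed flag. For distinct weights this is, up to smooth factors, the fiber product of two Grothendieck resolutions that appears in \cite{BHS19}. When some $\gamma_i\gamma_k^{-1}$ equals $\chi$, the further equations are those given by \eqref{rel}.
\end{rem}

\section{Appendix: two lemmas on alphabets}

We return to the setting of Section \ref{sectann} and fix an alphabet $\cG$. The first lemma is used in Section \ref{secrel} and the second in Section \ref{secring}.

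\begin{lemma}\label{bracket}
Let $n\ge1$. Every $u\in\fu^{n+1}$ of degree $\gamma$ can be written as $\sum_{g\in\cG}[g,u_g]$, with $u_g\in\fu^n$ of degree $\gamma(\deg g)^{-1}$.
\end{lemma}

\begin{proof}
All but finitely many letters vanish on a given object. So $(u_g)\mapsto\sum_g[g,u_g]$ is a well-defined continuous map
\[ \prod_{g\in\cG}(\fu^n)_{\gamma(\deg g)^{-1}}\to(\fu^{n+1})_\gamma. \]
Its source is linearly compact, so its image is closed. Let $\fn$ be the image of $\fu$ in some $\End(\omega(W))$. The letters span $\fn/[\fn,\fn]$, so they generate the nilpotent Lie algebra $\fn$. The Jacobi identity then gives $\fn^{n+1}=\sum_g[g,\fn^n]$. Taking components of degree $\gamma$, we see that the image is also dense.
\end{proof}

Let $\Sh(\cG)$ be the vector space with basis the words in $\cG$, equipped with the shuffle product. Let $P=E[X]\otimes_E\Sh(\cG)$. We view its elements as finitely supported functions $f$ of a class $\delta\in X$ and a word $w$. We grade $P$ by the first variable, and we let $g\in\cG$ act by
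\[ (gf)(\delta,w)=f(\delta(\deg g)^{-1},wg). \]
Let $P_n\subset P$ be the space of functions supported on words of length at most $n$.

\begin{lemma}\label{shuffle}
The algebra $P$ is an ind-object of $\cN(\cG)$ that represents the functor $D\mapsto D^\vee$, and its multiplication corresponds to the tensor product of linear forms. Its socle is $P_0=E[X]$. The $P_n$ form an algebra filtration by subobjects, with graded algebra $P_0\otimes_E\Sh(\cG)$, where $\Sh(\cG)$ is viewed as a sum of unit objects.
\end{lemma}

\begin{proof}
The letters map $P_n$ to $P_{n-1}$, and every element of $P$ generates a finite-dimensional subobject. The common kernel of the letters is $P_0$. This gives the statements about the socle and the filtration.

For $D$ in $\cN(\cG)$ and $\lambda\in D^\vee$, define $\phi_\lambda\colon D\to P$ by $\phi_\lambda(v)(\delta,w)=\lambda(wv_\delta)$. Here $v_\delta$ is the component of degree $\delta$ of $v$, and a word acts as the product of its letters. The function $\phi_\lambda(v)$ has finite support, and $\phi_\lambda$ respects the grading and the letters. The map $\lambda\mapsto\phi_\lambda$ is a bijection onto $\Hom(D,P)$. Its inverse sends $\phi$ to the form $v\mapsto\sum_\delta\phi(v)(\delta,\varnothing)$. Finally, by the Leibniz rule, $w(v\otimes v')$ is the sum of the $w'v\otimes w''v'$ over all ways of splitting $w$ into complementary subwords $w'$ and $w''$. This says that $\phi_{\lambda\otimes\lambda'}(v\otimes v')=\phi_\lambda(v)\phi_{\lambda'}(v')$.
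\end{proof}

\end{document}
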